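\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\X}{\mathcal X}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\ind}{\mathbf 1}

\title[Mallows mixtures with many components]{Polynomial-time estimation in Mallows mixtures with many components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We observe independent rankings of $d$ items, drawn from a mixture of $k$ Mallows distributions with a common dispersion $q<1$. The central rankings and their weights are unknown and arbitrary. The known guarantees for recovering them are at least exponential in $k$. For every fixed $q$, we construct an estimator of the mixing distribution that has $\ell^1$ error $\eta$, uses $k^{O(1)}\eta^{-2}\log d$ observations, and runs in time polynomial in $d$, $k$ and $1/\eta$. It deconvolves weighted moments, with a weight function built from the data. The same procedure solves noisy population recovery on $\{0,1\}^d$, at noise correlation $\mu$, from $(2/\mu)^{O(\log k)}\eta^{-2}\log d$ observations. This last exponent is optimal up to a universal constant.
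\end{abstract}

\maketitle

{\small\noindent{\bf MSC 2020}: Primary 62F07, 62H30; Secondary 68Q32, 60B15.}

\section{Introduction}

A ranking of $d$ items is a permutation $x\in\Sym_d$, where $x(j)$ is the item in position $j$. The data are $n$ independent rankings
\begin{equation}\label{model}
Z_i=X_i\,\varepsilon_i,\qquad i=1,\dots,n,
\end{equation}
the product being composition. The hidden $X_i$ have an unknown distribution $P$ with at most $k$ atoms. The errors $\varepsilon_i$ are independent of the $X_i$ and follow the distribution of Mallows (1957),
\begin{equation}\label{mallows}
f_\varepsilon(g)=\frac{q^{\inv(g)}}{[d]!},\qquad [d]!=\prod_{j=1}^d\frac{1-q^j}{1-q},
\end{equation}
where $q\in(0,1)$ and $\inv(g)$ is the number of inversions of $g$. Given $X_i=x$, the probability of a ranking $z$ thus decreases geometrically with its Kendall distance to $x$. The atoms of $P$ are called the centres. The dispersion $q$ is known, except in Section \ref{sec:general}.

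The question is whether, for fixed $q$, the distribution $P$ can be estimated with a sample size and a running time polynomial in both $d$ and $k$. We assume no separation between the centres and no lower bound on their weights.

Model \eqref{model} makes sense on any finite group. A second classical case is $\{0,1\}^d$ with addition modulo $2$, where the bits of $\varepsilon_i$ are independent and equal to $1$ with probability $(1-\mu)/2$, for a known $\mu\in(0,1]$. This is the noisy population recovery problem.

\subsection*{Previously known results}
For rankings, Awasthi \textit{et al.} (2014) give a polynomial-time algorithm for two components. Chierichetti \textit{et al.} (2015) treat well separated centres and study identifiability. Liu and Moitra (2018) obtain polynomial time for every fixed $k$, even with unequal dispersions, but the degree of their polynomial grows polynomially with $k$. For a common dispersion and fixed $k$, Mao and Wu (2022) reduce the sample size to order $\log d$. They also determine its dependence on $q$ when $q\to1$ with $d$ and $k$ fixed. For centres that are not separated, all these guarantees are at least exponential in $k$. De, O'Donnell and Servedio (2021) reach time $d^{O(\log k)}$ for several error distributions that are invariant under conjugation, which \eqref{mallows} is not. To our knowledge, no bound polynomial in $k$ was known for \eqref{mallows}, even on the sample size alone.

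Population recovery was introduced, for erasures, by Dvir \textit{et al.} (2012). For bit flips, Wigderson and Yehudayoff (2016) obtain a dependence on $k$ of the form $k^{O(\log k)}$ when $\mu$ is fixed. Lovett and Zhang (2015) lower the exponent to $O(\log\log k+\log(1/\mu))$. De, Saks and Tang (2016) give the first exponent that does not depend on $k$. It is of order $\mu^{-4}$, up to logarithmic factors. Without a bound on $k$, the sample size can be exponential in a power of $d$; see Polyanskiy \textit{et al.} (2017) and De, O'Donnell and Servedio (2020).

\subsection*{Our results}
We answer the question positively. In the Mallows model,
\[
k^{C\gamma(q)}\,\eta^{-2}\log(d/\delta)\ \text{ observations},\qquad
\gamma(q)=\frac{1}{1-q}\log^2\frac{2}{1-q},
\]
suffice to estimate $P$ within $\eta$ in $\ell^1$ norm, with probability $1-\delta$ and in polynomial time (Theorem \ref{th:mallows}). Here $C$ is universal. The exponent of $k$ has to diverge as $q\to1$, but we do not determine its exact order. For binary strings we do: it is $\log(2/\mu)$, for all $k$ and $\mu$ (Theorems \ref{th:cube} and \ref{th:lower}).

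The starting point is the method of Dedecker, Samson and Taupin (2011) for autoregressions observed with error. Write $T\varphi(x)=\E\varphi(x\varepsilon)$. The statistic $T^{-1}\varphi(Z)$ is unbiased for $\E\varphi(X)$, but it may be far too large to be useful. Those authors multiply by a weight $w$ that leaves the target unchanged and for which $T^{-1}(w\varphi)$ is bounded. The weighted moments are then estimated without bias, at the parametric rate.

Here the target is the mass that $P$ gives to a candidate centre. Our weight is close to $1$ at the candidate and close to $0$ at the distant centres. Three further ingredients are needed.
\begin{enumerate}
\item Under Mallows noise, multiplying a function by a pairwise comparison increases the supremum norm of its deconvolution by a factor that does not depend on $d$ (Lemma \ref{lem:mult}).
\item A suitable weight can be found from moments of order $O(\log k)$, with no knowledge of the centres (Lemma \ref{lem:weight}).
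\item The nearby centres can be removed one scale at a time without raising the order of the moments (Lemma \ref{lem:cell}).
\end{enumerate}

Several tools come from earlier work. On the cube, weights of the form $TW$, with $W$ a test rejecting distant strings, are due to Lovett and Zhang (2015). The corresponding weighted Fourier coefficients are estimated by De, Saks and Tang (2016). In both papers $W$ is built from a list containing the support. The tree search is that of Dvir \textit{et al.} (2012). We also use the enumeration of frequent sets of Agrawal and Srikant (1994), geometric subsampling as in Valiant and Vazirani (1986), the recovery of a sparse signal from most of its Fourier coefficients (Donoho and Stark, 1989), and iterative hard thresholding (Blumensath and Davies, 2009).

Section \ref{sec:proc} defines the estimator on a general finite group, and Section \ref{sec:prop} states its properties. Section \ref{sec:models} applies them to the two models and gives lower bounds. Section \ref{sec:general} deals with an unknown dispersion. Appendix \ref{app:mallows} establishes the required facts on the Mallows distribution, and Appendix \ref{app:proofs} proves the theorems.

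\section{Estimation procedure}\label{sec:proc}

\subsection{Notations}
Let $\X$ be a finite group. For a signed measure $\nu$ on $\X$, put $\nu(\varphi)=\sum_x\nu(x)\varphi(x)$ and $\|\nu\|_1=\sum_x|\nu(x)|$. The convolution $\nu\star f_\varepsilon$ is defined by $(\nu\star f_\varepsilon)(\varphi)=\nu(T\varphi)$, so $Z_i$ has law $P\star f_\varepsilon$. A measure is called \emph{admissible} if it is nonnegative, has mass at most $1$ and has at most $k$ atoms. Binary vectors are identified with sets, and $\|v\|$ is the Euclidean norm.

Throughout, $d,k\ge2$ and $\eta,\delta\in(0,1/2]$. The letter $C$ denotes a universal constant that may change from line to line. Running times count real arithmetic operations and draws of uniform random numbers.

\subsection{Assumptions}\mbox{}

\smallskip
\noindent$\bullet$ \textbf{Assumption on $f_\varepsilon$}
\begin{itemize}
\item[$(\mathbf N)$] The operator $T$ is invertible.
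\end{itemize}

\noindent$\bullet$ \textbf{Assumption on $\X$}
\begin{itemize}
\item[$(\mathbf A)$] There is a tree of subsets of $\X$, called cells, with root $\X$ and depth at most $d$. Its leaves are singletons, and every other cell is partitioned by at most $d$ children. Each cell $\Gamma$ other than the root comes with a map $c=(c_1,\dots,c_p):\X\to\{0,1\}^p$, $p\le d$, such that $\Gamma=\{x:c(x)=0\}$.
\end{itemize}
For a given cell, set
\[
\chi_i=(-1)^{c_i},\qquad B_i\varphi=T^{-1}(\chi_i\,T\varphi),\qquad \xi_i=T^{-1}c_i=(1-B_i1)/2 .
\]

\noindent$\bullet$ \textbf{Deconvolution conditions.} There is a known $\Lambda\ge1$ such that the following hold for every cell.
\begin{itemize}
\item[$(\mathbf C_1)$] Given $i$ and $z\in\X$, one can draw a pair $(\omega,z')\in[-\Lambda,\Lambda]\times\X$ such that $\E[\omega\,\varphi(z')]=B_i\varphi(z)$ for all $\varphi$.
\item[$(\mathbf C_2)$] For all $x\in\X$ and $v\in\R^p$, \ $\log\E\exp\langle v,\xi(x\varepsilon)-c(x)\rangle\le\Lambda^2\|v\|^2/8$.
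\end{itemize}
We also suppose that multiplying in $\X$, drawing $\varepsilon$, listing the children of a cell and making the draw in $(\mathbf C_1)$ take time polynomial in $d$.

\subsection{Definition of the estimator}
The tuning parameters are
\begin{gather*}
h=\lceil\log_2(8k)\rceil,\qquad D=10h,\qquad \ell=\lceil26+4\log_2\Lambda\rceil,\qquad J=3\ell,\\
\tau=2^{-D\ell},\qquad s=\Lambda\sqrt{2D\ell},\qquad \rho=1/(4k),\qquad \alpha=\Lambda^{-D}\tau^2 .
\end{gather*}
Note that $1/\alpha\le(2\Lambda)^{C\log k}$. Steps 1 to 3 below approximate an admissible measure $R$. Step 4 applies them to successive residuals of $P$.

\medskip
\noindent\textbf{Weighted moments.}
Fix a cell. Given $z$, make the draws of $(\mathbf C_1)$ independently for $i=1,\dots,p$, and put $\tilde\xi_i=(1-\omega_i)/2$. Then $\tilde\xi_i$ has mean $\xi_i(z)$. For a finite set $\V$ of nonzero vectors of $\R^p$, let
\[
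W(z)=\PP\big(\langle v,\tilde\xi\rangle\le s\|v\|\text{ for all }v\in\V\big),\qquad w=TW,\qquad Q(x)=w(x)R(x).
\]
For $U\subset\{1,\dots,p\}$, put $\chi_U=\prod_{i\in U}\chi_i$ and $B_U=\prod_{i\in U}B_i$. Since $T^{-1}(w\chi_U)=B_UW$,
\begin{equation}\label{unbiased}
Q(\chi_U)=(R\star f_\varepsilon)(B_UW).
\end{equation}
Let $|U|\le D$. Starting from $z$, make the draws of $(\mathbf C_1)$ for $i\in U$ one after the other, each from the point produced by the previous one. Multiply the numbers $\omega$ obtained by the indicator that the final point passes the tests defining $W$. The result is a random variable $Y_U(z)$ with
\begin{equation}\label{Y}
\E Y_U(z)=B_UW(z),\qquad |Y_U(z)|\le\Lambda^D .
\end{equation}

Steps 1 to 3 see $R$ only through estimates $a(U)$ of $Q(\chi_U)$, for $|U|\le D$. These depend on the cell and on $\V$. They are computed when first needed and then stored. We call them \emph{accurate} if
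\[
|a(U)-Q(\chi_U)|\le\tau^2\quad\text{for all }|U|\le D .
\]

\medskip
\noindent\textbf{Step 1: choice of the weight.}
For $|S|\le D$, the mass $Q\{x:S\subset c(x)\}$ is estimated by
\[
\widehat\kappa(S)=2^{-|S|}\sum_{U\subset S}(-1)^{|U|}a(U).
\]
Call $S$ frequent if $\widehat\kappa(S)\ge\tau$. Let $\G_t$ consist of the sets of size $t$ all of whose subsets are frequent. For $|S|<D$, define $v^S\in\R^p$ by $v^S_i=\widehat\kappa(S\cup\{i\})$ if $i\notin S$ and $S\cup\{i\}$ is frequent, and $v^S_i=0$ otherwise.

Start with $\V=\emptyset$. Scan $\G_0,\dots,\G_{D-1}$ in this order, building each family from the previous one. At the first $S$ such that
\begin{equation}\label{violation}
\|v^S\|>4s\,\widehat\kappa(S),
\end{equation}
add $v^S$ to $\V$ and restart the scan with the new weight. Stop when a complete scan finds no such $S$.

\medskip
\noindent\textbf{Step 2: estimation of the mass of the cell.}
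This step uses a completion rule. Let $V$ be a set with $|V|\le D+h$. The Fourier coefficients of a signed measure $\nu$ on $\{0,1\}^V$ are $\nu^*(U)=\sum_y\nu(y)(-1)^{|y\cap U|}$. Suppose that numbers $a'(U)$ are given for $U\subset V$, $|U|\le D$. Put $\nu_0=0$. Let $g_t$ have Fourier coefficients $a'(U)$ for $|U|\le D$ and $\nu_t^*(U)$ for $|U|>D$. Let $\nu_{t+1}$ keep the $k$ entries of $g_t$ of largest modulus (all of them if $2^{|V|}\le k$) and vanish elsewhere. The measure $\nu_{D\ell}$ is the \emph{completion} of $a'$ on $V$.

Draw independent uniform variables $u_1,\dots,u_p$ on $[0,1]$. Put $A_{-1}=\emptyset$ and
\[
A_j=\{i:u_i\le2^{j-J}\}\quad(0\le j\le J),\qquad e_j=2^h8^{hj}\tau\quad(0\le j\le J+1).
\]
Let $a_0=a$, for the weight chosen in Step 1. For $j=0,\dots,J$, define the following.
\begin{itemize}
\item For $|S|\le h$ and $|U|\le D$, $b_j(S,U)$ is the integral of $y\mapsto\ind_{S\subset y}(-1)^{|y\cap U|}$ against the completion of $a_j$ on $S\cup U$.
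\item $\F_j$ is the family of sets $S\subset A_j$, $|S|\le h$, such that $b_j(S',\emptyset)>2^he_j$ for all $S'\subset S$.
\item $a_{j+1}(U)=\sum_{S\in\F_j}(-1)^{|S|}b_j(S,U)$.
\end{itemize}
The families $\F_j$ are listed by increasing size and stored. The other quantities are evaluated recursively, when needed. The output is $a_{J+1}(\emptyset)$.

\medskip
\noindent\textbf{Step 3: search.}
Keep the root and go down the tree. For each child of a kept cell, run Step 1 and take the median of $N$ independent runs of Step 2. Keep the child if this median exceeds $\rho$. For a kept leaf $\{y\}$, let $\widetilde R(y)$ be its median minus $\rho$. Put $\widetilde R=0$ elsewhere.

\medskip
\noindent\textbf{Step 4: refinement.}
Let $t_*=\lceil\log_2(1/\eta)\rceil$ and $P_0=0$. For $t=0,\dots,t_*-1$, put
\[
\delta_t=2^{t-t_*}\delta,\qquad n_t=\lceil C_0D\,4^t\alpha^{-2}\log(d/\delta_t)\rceil,\qquad N=\lceil C_0\log(kd/\delta_t)\rceil,
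\]
where $C_0$ is a large universal constant. Take $k+1$ new batches, numbered from $0$ to $k$. Each contains $n_t$ observations $Z_i$ and $n_t$ simulated variables $Z_i'$ with law $(P_t/\|P_t\|_1)\star f_\varepsilon$. Run Step 3 for $R=2^t(P-P_t)$, with
\begin{equation}\label{aU}
a(U)=\frac{2^t}{n_t}\sum_{i=1}^{n_t}\big(Y_U(Z_i)-\|P_t\|_1\,Y_U(Z_i')\big)
\end{equation}
computed on batch number $|\V|$. The second term is omitted if $P_t=0$. Set $P_{t+1}=P_t+2^{-t}\widetilde R$. The estimator is
\begin{equation}\label{estimator}
\widehat P=P_{t_*}.
\end{equation}
If $|\V|$ ever exceeds $k$, or if the time bound of Theorem \ref{th:main} is exceeded, the procedure stops and returns $0$.

\section{Properties of the estimator}\label{sec:prop}

\subsection{Accuracy and running time}

\begin{theo}\label{th:main}
Consider Model \eqref{model} on $\X$ under $(\mathbf N)$, $(\mathbf A)$, $(\mathbf C_1)$ and $(\mathbf C_2)$. For a universal constant $C$, put $K=(2\Lambda)^{C\log k}$. The estimator \eqref{estimator} uses at most $K\eta^{-2}\log(d/\delta)$ observations. Its running time is at most $K\eta^{-2}\log^2(d/\delta)$ times a polynomial in $d$. For every $P$ with at most $k$ atoms, with probability at least $1-\delta$,
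\begin{equation}\label{guarantee}
0\le\widehat P\le P\qquad\text{and}\qquad\|\widehat P-P\|_1\le\eta .
\end{equation}
\end{theo}

On the event \eqref{guarantee}, every atom of $\widehat P$ is a true centre, and every centre of weight larger than $\eta$ is found exactly.

\subsection{Stability of the deconvolution}
The same argument gives a deterministic inequality in which $d$ does not appear.

\begin{theo}\label{th:stab}
Under the assumptions of Theorem \ref{th:main}, every signed measure $\nu$ on $\X$ with at most $k$ atoms satisfies
\[
\|\nu\star f_\varepsilon\|_1\ge(2\Lambda)^{-C\log k}\,\|\nu\|_1 .
\]
\end{theo}

\section{Study of the two models}\label{sec:models}

\subsection{Mallows mixtures}
For $1\le j\le d$, associate with each ordering $y_1,\dots,y_j$ of the items $1,\dots,j$ the cell of rankings that induce it. The children of this cell are obtained by inserting item $j+1$. For $i<j$, let $c_i(x)=1$ if $x$ places $y_{i+1}$ before $y_i$, and $c_i(x)=0$ otherwise. Then $(\mathbf A)$ holds, and each item occurs in at most two of the comparisons $c_i$.

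Appendix \ref{app:mallows} proves $(\mathbf N)$, $(\mathbf C_1)$ and $(\mathbf C_2)$ with $\Lambda=60(1-q)^{-5/2}\Lambda_1$, where
\begin{equation}\label{Lambda1}
\Lambda_1=1+\frac{2}{\prod_{j\ge1}(1-q^j)}\sum_{m\ge2}\frac{m\,q^{m(m-1)/2}}{(1-q)^{3m}}\le e^{C\gamma(q)} .
\end{equation}
Theorems \ref{th:main} and \ref{th:stab} therefore give the following result.

\begin{theo}\label{th:mallows}
Consider Model \eqref{model} on $\Sym_d$ with errors \eqref{mallows}. The estimator \eqref{estimator} satisfies \eqref{guarantee} with probability at least $1-\delta$. It uses at most
\[
k^{C\gamma(q)}\eta^{-2}\log(d/\delta)\ \text{ observations and }\ k^{C\gamma(q)}d^{C}\eta^{-2}\log^2(d/\delta)\ \text{ operations.}
\]
Moreover, any two distributions $P$ and $P'$ with at most $k$ atoms satisfy
\[
\|P\star f_\varepsilon-P'\star f_\varepsilon\|_1\ge k^{-C\gamma(q)}\|P-P'\|_1 .
\]
\end{theo}

\subsection{Noisy population recovery}
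On $\{0,1\}^d$, the operator $T$ multiplies the character indexed by $U$ by $\mu^{|U|}$, so $(\mathbf N)$ holds. A cell consists of the strings with a given prefix $y$, and $c_i(x)=\ind_{x_i\ne y_i}$. Let $z^{(i)}$ be $z$ with its $i$-th bit flipped. If $\varphi_0$ and $\varphi_1$ do not depend on this bit, then $B_i(\varphi_0+\chi_i\varphi_1)=\mu^{-1}\chi_i\varphi_0+\mu\varphi_1$. In other words,
\[
B_i\varphi(z)=\frac{\chi_i(z)}{\mu}\Big(\frac{1+\mu^2}{2}\,\varphi(z)+\frac{1-\mu^2}{2}\,\varphi(z^{(i)})\Big).
\]
This is $(\mathbf C_1)$ with $\Lambda=1/\mu$. The variables $\xi_i(x\varepsilon)$ are independent and range over intervals of length $1/\mu$, so Hoeffding's lemma gives $(\mathbf C_2)$. We obtain the next result.

\begin{theo}\label{th:cube}
On $\{0,1\}^d$, for every $\mu\in(0,1]$, Theorem \ref{th:main} holds with $K=(2/\mu)^{C\log k}$. Every signed measure with at most $k$ atoms satisfies $\|\nu\star f_\varepsilon\|_1\ge(\mu/2)^{C\log k}\|\nu\|_1$.
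\end{theo}

The last statement removes the factor $k^{O(\log\log k)}$ from the reverse Bonami--Beckner inequality of Lovett and Zhang (2015).

\subsection{Lower bounds}
The following bound rests on the familiar parity example. Liu and Moitra (2018) and Mao and Wu (2022) use closely related constructions for rankings.

\begin{theo}\label{th:lower}
There are universal constants $c_0,\eta_0>0$ with the following property. Let $m=\lfloor\log_2k\rfloor$, $d\ge2m$ and $\eta\le\eta_0$. In the Mallows model, put $\mu=(1-q)/(1+q)$. In either model, suppose that an estimator has $\ell^1$ error at most $\eta$ with probability at least $3/4$, for every $P$ with at most $k$ atoms. Then its sample size satisfies
\[
n\ge c_0\max(2^m,\mu^{-2m})\,\eta^{-2}\ge c_0\,(2/\mu)^{(\log_2k)/3}\eta^{-2}.
\]
\end{theo}

\begin{remark}
Up to the factor $\log d$, the sample complexity of noisy population recovery in $\ell^1$ norm is thus $(2/\mu)^{\Theta(\log k)}\eta^{-2}$. For Mallows mixtures with fixed $q$ it is $k^{\Theta(1)}\eta^{-2}$. As $q\to1$, a gap remains between the lower exponent, of order $\log(1/(1-q))$, and the upper exponent, of order $\gamma(q)$. In particular, for fixed $k$ and $q\to1$, the bounds of Mao and Wu (2022) are better than ours. Our universal constants are large and have not been optimized.
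\end{remark}

\section{An estimator for unknown dispersion}\label{sec:general}

The pair $(P,q)$ need not be identifiable, as the case $d=k=2$ shows. The distribution of the observations can still be estimated by a member of the model.

\begin{theo}\label{th:unknown}
Fix $q_0<1$, and suppose only that $q\in(0,q_0]$. With a sample size and a running time polynomial in $d$, $k$, $1/\eta$ and $1/\delta$, one can compute a mixture of at most $k$ Mallows distributions, with a common dispersion, that is within $\eta$ of $P\star f_\varepsilon$ in $\ell^1$ norm with probability at least $1-\delta$.
\end{theo}

\appendix

\section{Properties of the Mallows distribution}\label{app:mallows}

Put $\theta=1-q$. For $\sigma\in\Sym_d$, let $G_a=\#\{b>a:\sigma(b)<\sigma(a)\}$. Then $\sigma(a)$ is the $(G_a+1)$-th smallest value outside $\{\sigma(1),\dots,\sigma(a-1)\}$. The map $\sigma\mapsto(G_a)_a$ is a bijection onto $\prod_a\{0,\dots,d-a\}$, and $\inv(\sigma)=\sum_aG_a$. Under \eqref{mallows}, the $G_a$ are therefore independent, with $\PP(G_a=g)$ proportional to $q^g$. In particular, $\varepsilon$ can be drawn in polynomial time.

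\subsection{Inversion of the noise}
We identify signed measures with elements of the group algebra $\R[\Sym_d]$, on which $\|\cdot\|_1$ is submultiplicative. A ranking is read as a word, and multiplication on the right permutes its positions. For an interval $I$ of positions, let $\Sym_I$ be the subgroup that permutes $I$, let $r_I$ be the reversal of $I$, and put
\[
M_I=\sum_{g\in\Sym_I}q^{\inv(g)}g,\qquad M_\emptyset=1,\qquad M=M_{[1,d]}.
\]
Thus $\nu\star f_\varepsilon=\nu M/[d]!$. Elements attached to disjoint intervals commute.

Cut $I$ into consecutive intervals $I_1,\dots,I_l$. Each $g\in\Sym_I$ is uniquely a product $g'g''$, where $g'$ permutes the letters inside each block and $g''$ interleaves the blocks without changing their internal orders. The inversions within blocks and between blocks add up, so $\inv(g)=\inv(g')+\inv(g'')$. Hence
\begin{equation}\label{shuffle}
M_I=M_{I_1}\cdots M_{I_l}\,\Sh(I_1,\dots,I_l),\qquad \Sh(I_1,\dots,I_l)=\sum_{g''}q^{\inv(g'')}g''.
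\end{equation}

We say that $A\in\R[\Sym_d]$ can be \emph{drawn with bound $\lambda$} if one can generate, in polynomial time, a pair $(\omega,g)$ with $|\omega|\le\lambda$ and $\E[\omega g]=A$. For a product, use independent draws; the bounds multiply. For a sum, select one term with probability proportional to its bound and rescale $\omega$; the bounds add.

The invertibility of $M$ is a result of Zagier (1992). Inversion formulas of the type below go back to that paper and to Duchamp \textit{et al.} (1997). We prove the version that we need.

\begin{lem}\label{lem:inverse}
Let $|I|=m\ge1$. Then $M_I$ is invertible, and $M_I^{-1}$ can be drawn with bound $\theta^{-2(m-1)}$. Put $L_I=(-1)^{m-1}q^{m(m-1)/2}\,r_IM_I^{-1}$. Then
\begin{equation}\label{polymer}
M_I^{-1}=\sum L_{I_1}\cdots L_{I_l},
\end{equation}
where the sum runs over all partitions of $I$ into nonempty intervals.
\end{lem}

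\begin{proof}
For $m=1$ we have $M_I=L_I=1$. Let $m\ge2$, take $I=[1,m]$, and argue by induction.

For $0\le j\le m$, let $E_j$ be the set of words on $1,\dots,m$ in which the letters $1,\dots,j$ occur in decreasing order and $j+1,\dots,m$ in increasing order. For $1\le j\le m$, let $F_j$ be the set of words in which $1,\dots,j$ occur in decreasing order and $j,\dots,m$ in increasing order. Put $F_0=F_{m+1}=\emptyset$. Comparing the positions of $j$ and $j+1$ shows that $E_j$ is the disjoint union of $F_j$ and $F_{j+1}$. Hence $\sum_j(-1)^j\sum_{g\in E_j}q^{\inv(g)}g=0$, that is,
\[
\sum_{j=0}^m(-1)^jq^{j(j-1)/2}\,r_{[1,j]}\Sh([1,j],[j+1,m])=0 .
\]
By \eqref{shuffle} and the induction hypothesis, this reads
\begin{equation}\label{witt}
1+\beta r_I=\Big(\sum_{j=1}^{m-1}L_{[1,j]}M_{[j+1,m]}^{-1}\Big)M_I,\qquad \beta=(-1)^mq^{m(m-1)/2}.
\end{equation}
Since $r_I^2=1$ and $|\beta|\le q$, the left side is invertible. So is $M_I$, and
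\[
M_I^{-1}=\frac{1-\beta r_I}{1-\beta^2}\sum_{j=1}^{m-1}L_{[1,j]}M_{[j+1,m]}^{-1}.
\]
This can be drawn with bound
\[
\theta^{-1}\sum_{j=1}^{m-1}q^{j(j-1)/2}\,\theta^{-2(m-2)}\le\theta^{-2(m-1)} .
\]
One draw makes two recursive calls, on complementary subintervals. There are thus fewer than $2m$ calls in all.

Finally, multiply \eqref{witt} on the right by $M_I^{-1}$. As $L_I=-\beta r_IM_I^{-1}$, we get $M_I^{-1}=\sum_{j=1}^mL_{[1,j]}M_{[j+1,m]}^{-1}$. Now \eqref{polymer} follows by induction.
\end{proof}

This proves $(\mathbf N)$. The norm of $T^{-1}$ grows exponentially with $d$. The next lemma shows that this growth cancels in $B_i$.

\begin{lem}\label{lem:mult}
Let $\chi(x)=\pm1$ according to the order of two given items in $x$, and let $B\varphi=T^{-1}(\chi\,T\varphi)$. Then $B$ satisfies $(\mathbf C_1)$ with the constant $\Lambda_1$ of \eqref{Lambda1}.
\end{lem}

\begin{proof}
Write $\chi[\nu]$ for the measure $x\mapsto\chi(x)\nu(x)$. Then $B\varphi(z)$ is the integral of $\varphi$ against $\chi[zM^{-1}]\,M$, so it is enough to draw this element with bound $\Lambda_1$.

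Let $i<j$ be the positions of the two items in $z$, and expand $M^{-1}$ by \eqref{polymer}. If a partition puts $i$ and $j$ in different blocks, the order of the two items is preserved. Hence $\chi=\chi(z)$ on the support of $zL_{I_1}\cdots L_{I_l}$.

Every other partition has a block $I$ that contains $i$ and $j$. Let $I^-$ and $I^+$ be the sets of positions to the left and to the right of $I$. By \eqref{polymer}, applied to $I^-$ and $I^+$, the partitions having $I$ as a block contribute $zL_IM_{I^-}^{-1}M_{I^+}^{-1}$. The last two factors do not move the two items. Therefore
\begin{equation}\label{local}
\chi[zM^{-1}]\,M=\chi(z)\,z+\sum_{I\ni i,j}(\chi-\chi(z))[zL_I]\;H_I,\qquad H_I=M_{I^-}^{-1}M_{I^+}^{-1}M .
\end{equation}

By \eqref{shuffle}, $H_I$ is the element $\Sh$ associated with the blocks $I^-$, $I^+$ and the singletons of $I$. Its coefficients are thus nonnegative. For $|I|=m$, their sum is
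\[
\frac{[d]!}{[\,|I^-|\,]!\;[\,|I^+|\,]!}\le\frac{\theta^{-m}}{\prod_{l\ge1}(1-q^l)} .
\]
After normalization, $H_I$ is the law of the factor $g''$ of a Mallows permutation, so it can be drawn with this bound. By Lemma \ref{lem:inverse}, $(\chi-\chi(z))[zL_I]$ can be drawn with bound $2q^{m(m-1)/2}\theta^{-2m}$. Fewer than $m$ intervals of length $m$ contain both $i$ and $j$. Adding the bounds in \eqref{local} gives $\Lambda_1$.

It remains to check the inequality in \eqref{Lambda1}. Since $1-q^l\ge lq^{l-1}\theta$,
\[
-\log\prod_{j\ge1}(1-q^j)=\sum_{l\ge1}\frac{q^l}{l(1-q^l)}\le\frac{\pi^2}{6\theta}.
\]
The $m$-th term of the series in \eqref{Lambda1} is at most
\[
2^{-m}\exp\big(m\log(4\theta^{-3})-\theta m(m-1)/2\big),
\]
and the argument of this exponential is at most $C\gamma(q)$ for every $m$.
\end{proof}

\subsection{Concentration}

\begin{lem}\label{lem:conc}
Let $F:\Sym_d\to\R$ satisfy $|F(\sigma)-F(\sigma')|\le\sum_a\lambda_a\ind_{\sigma(a)\ne\sigma'(a)}$, where $0\le\lambda_a\le\theta^2/4$. If $\sigma$ has law \eqref{mallows}, then
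\[
\log\E e^{F(\sigma)-\E F(\sigma)}\le108\,\theta^{-5}\sum_a\lambda_a^2 .
\]
\end{lem}

\begin{proof}
Put $\lambda_a=0$ for $a>d$. Fix $a$ and $G_1,\dots,G_{a-1}$. Let $\Delta(g)$ be the conditional mean of $F$ given also $G_a=g$, minus the same mean given $G_a=0$. Then $\Delta(0)=0$.

For $g\ge1$, couple the two permutations by using the same $G_{a+1},\dots,G_d$. After step $a$, the two increasing lists of unused values agree beyond their first $g$ entries. Suppose that, before a step $b>a$, they agree beyond their first $g'$ entries. If $G_b\ge g'$, this remains true after the step. If $G_b<g'$, they then agree beyond their first $g'-1$ entries. So the lists coincide once $g$ of the later variables $G_b$ have been equal to $0$.

The events $\{G_b=0\}$ are independent, and each has probability at least $\theta$. Let $p_{g,j}$ be the probability that the $g$-th success in Bernoulli trials of parameter $\theta$ occurs at time $j$ or later. Then
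\[
|\Delta(g)|\le\sum_{j\ge0}p_{g,j}\lambda_{a+j},\qquad\sum_{j\ge0}p_{g,j}=1+\frac g\theta\le\frac{2g}\theta .
\]
It follows that $|\Delta(g)|\le g\theta/2$ and, by the Cauchy--Schwarz inequality, that $\Delta(g)^2\le(2g/\theta)\sum_jp_{g,j}\lambda_{a+j}^2$.

Write $\Delta=\Delta(G_a)$. The $a$-th increment of the Doob martingale of $F$ is $\Delta-\E\Delta$, the expectation being over $G_a$. Since $\PP(G_a=g)\le e^{-\theta g}$,
\[
\log\E e^{\Delta-\E\Delta}\le\E(e^\Delta-1-\Delta)\le\tfrac12\E\big(\Delta^2e^{|\Delta|}\big)
\le\sum_{g\ge1}e^{-\theta g/2}\,\frac g\theta\sum_{j\ge0}p_{g,j}\lambda_{a+j}^2 .
\]
This bound does not depend on $G_1,\dots,G_{a-1}$. Its sum over $a$ is at most
\[
2\theta^{-2}\sum_{g\ge1}g^2e^{-\theta g/2}\sum_a\lambda_a^2 .
\]
To conclude, note that $\sum_gg^2e^{-\theta g/2}\le2(1-e^{-\theta/2})^{-3}\le54\,\theta^{-3}$.
\end{proof}

\noindent\textbf{Verification of $(\mathbf C_2)$.}
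The functions of the positions of two given items form a space that is invariant under $T$, hence under $T^{-1}$. So $\xi_i(z)$ depends only on the positions in $z$ of the two items compared by $c_i$. By Lemma \ref{lem:mult}, it ranges over an interval of length $\Lambda_1$. The position of an item $y$ in $x\varepsilon$ is $\sigma(x^{-1}(y))$, where $\sigma=\varepsilon^{-1}$ also has law \eqref{mallows}.

Write $v=v'+v''$, where $v'$ keeps the coordinates of modulus at most $\theta^2/(8\Lambda_1)$. Each item occurs in at most two comparisons. Hence $\langle v',\xi(x\varepsilon)\rangle$, as a function of $\sigma$, satisfies the hypothesis of Lemma \ref{lem:conc} with $\sum_a\lambda_a^2\le4\Lambda_1^2\|v'\|^2$. Its mean is $\langle v',c(x)\rangle$. For the other part we have, surely,
\[
|\langle v'',\xi(x\varepsilon)-c(x)\rangle|\le\Lambda_1\sum_i|v_i''|\le8\Lambda_1^2\theta^{-2}\|v''\|^2 .
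\]
The logarithm in $(\mathbf C_2)$ is therefore at most $432\,\theta^{-5}\Lambda_1^2\|v\|^2\le\Lambda^2\|v\|^2/8$. \qed

\section{Proofs of the theorems}\label{app:proofs}

In the first two subsections, $R$ is admissible, a cell $\Gamma$ is fixed, and the numbers $a(U)$ are accurate for every weight that is encountered.

\subsection{Study of the weight}

\begin{lem}\label{lem:weight}
Step 1 stops with $|\V|\le k$, after using at most $d\,(2\Lambda)^{Ch}$ numbers $a(U)$. The final weight satisfies $w\ge1-k\tau^2$ on $\Gamma$, and
\begin{equation}\label{radius}
Q(x)\ge2\tau\quad\Longrightarrow\quad|c(x)|\le h\,2^J/6 .
\end{equation}
\end{lem}

\begin{proof}
\textit{i) The tests.} Draw $\tilde\xi$ from $z=x\varepsilon$. Given $z$, its coordinates are independent and range over intervals of length $\Lambda$. Hoeffding's lemma and $(\mathbf C_2)$ give $\log\E\exp\langle v,\tilde\xi-c(x)\rangle\le\Lambda^2\|v\|^2/4$ for all $v$. Hence, for $v\ne0$ and either sign,
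\[
\PP\big(\pm\langle v,\tilde\xi-c(x)\rangle\ge s\|v\|\big)\le e^{-s^2/\Lambda^2}=e^{-2D\ell}\le\tau^2 .
\]
It follows that $w\ge1-|\V|\tau^2$ on $\Gamma$. Say that $x$ is \emph{removed} if $\langle v,c(x)\rangle\ge2s\|v\|$ for some $v\in\V$. In that case $w(x)\le\tau^2$.

\smallskip
\textit{ii) Each new vector removes a new atom.} Let $\kappa(S)$ be the $Q$-mass of the atoms that are not removed and satisfy $S\subset c(x)$. The removed atoms have total $Q$-mass at most $\tau^2$, so $|\widehat\kappa(S)-\kappa(S)|\le2\tau^2$. For a frequent set, $\kappa(S)/\widehat\kappa(S)$ thus lies in $[1-2\tau,1+2\tau]$.

Suppose that $v=v^S$ satisfies \eqref{violation}. Summing over the atoms counted in $\kappa(S)$, we get
\[
\sum_xQ(x)\langle v,c(x)\rangle=\sum_iv_i\,\kappa(S\cup\{i\})\ge(1-2\tau)\|v\|^2 .
\]
These atoms have total mass at most $(1+2\tau)\widehat\kappa(S)$. One of them therefore satisfies
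\[
\langle v,c(x)\rangle\ge\frac{\|v\|^2}{2\widehat\kappa(S)}\ge2s\|v\|,
\]
and it is removed when $v$ is added. As $R$ has at most $k$ atoms, $|\V|\le k$.

\smallskip
\textit{iii) Size of the families.} Put $\Sigma_t=\sum_{S\in\G_t}\widehat\kappa(S)^2$, so that $\Sigma_0\le2$. Each member of $\G_{t+1}$ contains $t+1$ members of $\G_t$. If no member of $\G_t$ satisfies \eqref{violation}, then
\[
(t+1)\Sigma_{t+1}\le\sum_{S\in\G_t}\|v^S\|^2\le16s^2\,\Sigma_t .
\]
Since $D\le16s^2$, every family reached during a scan satisfies
\begin{equation}\label{sizeG}
|\G_t|\le\frac{2}{\tau^2}\frac{(16s^2)^t}{t!}\le\frac2{\tau^2}\,(32e\,\ell\Lambda^2)^D .
\end{equation}
This gives the bound on the number of values $a(U)$ that are used. After the last scan, \eqref{sizeG} also holds for $t=D$.

\smallskip
\textit{iv) Proof of \eqref{radius}.} We may assume that $|c(x)|\ge D$. If $Q(x)\ge2\tau$, all subsets of $c(x)$ of size at most $D$ are frequent. Thus $(|c(x)|/D)^D\le\binom{|c(x)|}{D}\le|\G_D|$. By \eqref{sizeG},
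\[
|c(x)|\le D\,2^{1/D}\,4^\ell\,32e\,\ell\Lambda^2\le900\,h\,4^\ell\,\ell\Lambda^2 .
\]
The choice of $\ell$ gives $2^{\ell/2}\ge8192\,\Lambda^2$ and $2^{\ell/2}\ge\ell$. The last bound is therefore at most $h\,8^\ell/6$.
\end{proof}

\subsection{Study of the mass of a cell}

\begin{lem}\label{lem:completion}
Let $\nu$ be admissible on $\{0,1\}^V$, with $|V|\le D+h$, and let $\zeta\ge\tau$. Suppose that $|a'(U)-\nu^*(U)|\le\zeta$ for all $|U|\le D$. Then the completion of $a'$ is within $2^h\zeta$ of $\nu$ in $\ell^1$ norm.
\end{lem}

\begin{proof}
Let $Y$ be binomial with parameters $11h$ and $1/2$. The proportion of subsets of $V$ with more than $D$ elements is at most
\[
\PP(Y<h)\le2^h\,\E2^{-Y}=2^h(3/4)^{11h}\le2^{-h}.
\]
By Fourier inversion, $\|g_t-\nu\|_\infty\le\beta_t$, where $\beta_t=\zeta+2^{-h}\|\nu_t-\nu\|_1$.

At each kept entry, $\nu_{t+1}$ has error at most $\beta_t$. If an atom $y$ of $\nu$ is not kept, then some kept entry $y'$ is not an atom. Thus $|g_t(y)|\le|g_t(y')|\le\beta_t$, and $\nu(y)\le2\beta_t$. Consequently
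\[
\|\nu_{t+1}-\nu\|_1\le3k\beta_t\le3k\zeta+\tfrac38\|\nu_t-\nu\|_1 .
\]
After $D\ell$ steps, the error is at most $24k\zeta/5+\tau\le2^h\zeta$.
\end{proof}

\begin{lem}\label{lem:cell}
With probability at least $3/4$ over $u_1,\dots,u_p$, the output of Step 2 is within $\rho$ of $R(\Gamma)$. On the same event, $|\F_j|\le k2^h$ for all $j$.
\end{lem}

\begin{proof}
Let $Q_0$ be the restriction of $Q$ to the atoms with $Q(x)\ge2\tau$. Let $Q_j$ be the restriction of $Q_0$ to $\{x:c(x)\cap A_{j-1}=\emptyset\}$. These measures are admissible. Since $A_J=\{1,\dots,p\}$, the measure $Q_{J+1}$ is the restriction of $Q_0$ to $\Gamma$.

\smallskip
\textit{i) The good event.} We claim that, with probability at least $3/4$,
\begin{equation}\label{good}
|c(x)\cap A_j|\le h\quad\text{for all }0\le j\le J\text{ and all atoms }x\text{ of }Q_j .
\end{equation}
Fix an atom $x$ of $Q_0$. By \eqref{radius}, the probability that $|c(x)\cap A_0|>h$ is at most
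\[
\binom{|c(x)|}{h}2^{-Jh}\le(e/6)^h\le2^{-h}.
\]
Suppose next that $c(x)\cap A_{j-1}=\emptyset$ and $|c(x)\cap A_j|>h$ for some $j\ge1$. Then the order statistics of $(u_i)_{i\in c(x)}$ satisfy $u_{(1)}>u_{(h+1)}/2$. Given $u_{(h+1)}$, the $h$ smaller values are distributed as an independent uniform sample on $[0,u_{(h+1)}]$. This event thus has probability $2^{-h}$. The claim follows because $2k2^{-h}\le1/4$.

\smallskip
\textit{ii) The recursion.} Assume \eqref{good}. We prove by induction that
\begin{equation}\label{induction}
|a_j(U)-Q_j(\chi_U)|\le e_j\quad\text{for all }|U|\le D .
\end{equation}
For $j=0$, the error is at most $\tau^2+2k\tau\le e_0$. Assume \eqref{induction} for some $j\le J$. Lemma \ref{lem:completion}, applied to the image of $Q_j$ under $x\mapsto c(x)\cap(S\cup U)$, gives
\begin{equation}\label{bj}
|b_j(S,U)-Q_j(\ind_{S\subset c}\,\chi_U)|\le2^he_j .
\end{equation}
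By inclusion and exclusion,
\begin{equation}\label{incexc}
Q_{j+1}(\chi_U)=\sum_{S\subset A_j}(-1)^{|S|}\,Q_j(\ind_{S\subset c}\,\chi_U).
\end{equation}
Only the sets with $Q_j(\ind_{S\subset c})>0$ contribute. By \eqref{good}, there are at most $k2^h$ of them, and each has at most $h$ elements. By \eqref{bj}, they include all members of $\F_j$.

If one of these sets $S$ is not in $\F_j$, then $b_j(S',\emptyset)\le2^he_j$ for some $S'\subset S$. Its term in \eqref{incexc} then has modulus at most $Q_j(\ind_{S'\subset c})\le2^{h+1}e_j$. So the error of $a_{j+1}(U)$ is at most $k2^h\,2^{h+1}e_j\le e_{j+1}$, which completes the induction.

\smallskip
\textit{iii) Conclusion.} We have $e_{J+1}=2^{h+3h(3\ell+1)-10h\ell}=2^{-h(\ell-4)}$. By \eqref{induction} and Lemma \ref{lem:weight},
\[
|a_{J+1}(\emptyset)-R(\Gamma)|\le2^{-22h}+2k\tau+k\tau^2\le\rho .\qedhere
\]
\end{proof}

A run of Step 2 in which some $\F_j$ acquires more than $k2^h$ members is interrupted and given the value $0$. By Lemma \ref{lem:cell}, this does not affect the good event. With this convention, one evaluation of $a_{j+1}$ calls $a_j$ at most $2^{Ch}$ times, and listing $\F_j$ calls it at most $d\,2^{Ch}$ times. A run therefore makes at most $d\,2^{ChJ}\le d\,(2\Lambda)^{Ch}$ calls and completions in all.

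\subsection{Proof of Theorem \ref{th:main}}
Consider the property
\begin{equation}\label{invariant}
0\le P_t\le P\qquad\text{and}\qquad\|P-P_t\|_1\le2^{-t}.
\end{equation}
It holds for $t=0$. Condition on the first $t$ stages, and assume that it holds for $t$. Then $R=2^t(P-P_t)$ is admissible. We show that \eqref{invariant} holds for $t+1$ with probability at least $1-\delta_t$. Since $\sum_t\delta_t\le\delta$, this will prove \eqref{guarantee}.

\smallskip
\textit{i) The moments are accurate.} Call a cell relevant if its parent has positive $P$-mass. The relevant cells are not random, and there are at most $kd^2$ of them. Imagine that Step 1 is run on each, and that all the numbers $a(U)$ are computed for each weight encountered.

A weight with $|\V|=r$ depends only on batches $0,\dots,r-1$ and on the auxiliary draws made with them. Condition on these. By \eqref{unbiased} and \eqref{Y}, the statistic \eqref{aU} has mean $Q(\chi_U)$. Hoeffding's inequality, applied to its two parts, gives
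\[
\PP\big(|a(U)-Q(\chi_U)|>\tau^2\big)\le4\exp(-n_t\alpha^24^{-t}/8).
\]
There are at most $kd^2(k+1)(d+1)^D$ triples $(\Gamma,r,U)$. For $C_0$ large enough, all the numbers are accurate with probability at least $1-\delta_t/2$.

\smallskip
\textit{ii) The search succeeds.} Given accurate numbers, apply Lemma \ref{lem:cell} and Hoeffding's inequality. With probability at least $1-\delta_t/2$, the median attached to each relevant cell is within $\rho$ of its $R$-mass.

On this event, a kept child has positive $R$-mass, hence positive $P$-mass. By induction on the depth, only relevant cells are visited. If $R(y)>2\rho$, every cell containing $y$ is kept. At a kept leaf, $R(y)-2\rho\le\widetilde R(y)\le R(y)$. It follows that
\[
0\le\widetilde R\le R\qquad\text{and}\qquad\|R-\widetilde R\|_1\le2k\rho=1/2 .
\]
This is \eqref{invariant} for $t+1$.

\smallskip
\textit{iii) Cost.} The number of observations is
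\[
(k+1)\sum_{t<t_*}n_t\le CkD\alpha^{-2}4^{t_*}\sum_{i\ge1}4^{-i}\big(\log(d/\delta)+i\big)\le K\eta^{-2}\log(d/\delta).
\]
On the event above, stage $t$ visits at most $kd^2$ cells. For each of them it uses at most $Nd\,(2\Lambda)^{Ch}$ numbers $a(U)$ and completions. Each of these costs at most $n_t(2\Lambda)^{Ch}$ times a polynomial in $d$. Summing over $t$ gives the time bound, so the procedure is not stopped early. \qed

\subsection{Proof of Theorem \ref{th:stab}}
Let $\|\nu\|_1=1$, and suppose that $\|\nu\star f_\varepsilon\|_1\le\alpha$. The positive and negative parts $\nu_+$ and $\nu_-$ are admissible. Choose $y$ with $|\nu(y)|\ge1/k$. Run Steps 1 and 2 on the cell $\{y\}$, with the exact weighted moments of $\nu_+$ as the numbers $a(U)$.

By \eqref{unbiased} and \eqref{Y}, these numbers are within $\Lambda^D\alpha=\tau^2$ of the weighted moments of $\nu_-$. They are thus accurate for both measures. By Lemma \ref{lem:cell}, with probability at least $1/2$ the output is within $\rho$ of both $\nu_+(y)$ and $\nu_-(y)$. Then $|\nu(y)|\le1/(2k)$, a contradiction. \qed

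\subsection{Proof of Theorem \ref{th:lower}}
Both models contain the binary model in dimension $m$. On the cube, set the other bits of $X$ to $0$. In $\Sym_d$, take $P$ on the subgroup generated by $(1\,2),(3\,4),\dots,(2m-1\;2m)$, which is isomorphic to $\{0,1\}^m$. By \eqref{shuffle}, the noise first applies each of these transpositions independently, with probability $q/(1+q)=(1-\mu)/2$. It then applies an independent interleaving, which the statistician can simulate. It is thus enough to work on $\{0,1\}^m$.

Even without noise, estimating a distribution on $2^m\ge2$ points within $\eta\le\eta_0$ in $\ell^1$ norm, with probability $3/4$, requires at least a universal constant times $2^m\eta^{-2}$ observations; see for instance Canonne (2020).

Next, let $\chi(x)=(-1)^{|x|}$ and $P_\pm=2^{-m}(1\pm2\eta\chi)$, with $\eta\le1/4$. These distributions are at distance $4\eta$. The observations have laws $2^{-m}(1\pm2\eta\mu^m\chi)$. Their chi-square divergence, and hence their Kullback--Leibler divergence, is at most $22\,\eta^2\mu^{2m}$. An estimator as in the statement distinguishes the two laws of the sample, whose total variation distance is therefore at least $1/2$. Pinsker's inequality gives $n\ge\mu^{-2m}\eta^{-2}/44$.

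Finally, $\max(2^m,\mu^{-2m})\ge(2/\mu)^{2m/3}$ and $m\ge(\log_2k)/2$. \qed

\subsection{Proof of Theorem \ref{th:unknown}}
Write $f_q$ for the distribution \eqref{mallows}. The constant $\Lambda$ increases with $q$, so its value at $q_0$ is valid on all of $(0,q_0]$. Let $n\ge\eta^{-2}$ be the corresponding sample size in Theorem \ref{th:main}.

The derivative in $q$ of the law of $G_a$ has $\ell^1$ norm at most $2(1-q_0)^{-2}$. Hence
\[
\|f_q-f_{q'}\|_1\le2d\,(1-q_0)^{-2}|q-q'| .
\]
A fixed grid of polynomial size in $(0,q_0]$ therefore contains a point $q'$ with $\|f_q-f_{q'}\|_1\le2\delta/n\le\eta$.

Compute \eqref{estimator} for every point of the grid, on the same sample. Discard the outputs that vanish or have more than $k$ atoms. Normalize the others and convolve each with its own noise. This gives candidates $g_1,\dots,g_L$, which can be evaluated and simulated in polynomial time. The law of the sample under $q$ is within $\delta$, in total variation, of its law under $q'$. So, with probability at least $1-2\delta$, some candidate, say $g_1$, is within $3\eta$ of $g=P\star f_q$.

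We select a candidate by the minimum distance method of Yatracos (1985). Let $E_{ij}=\{g_i>g_j\}$. With $C\eta^{-2}\log(2L/\delta)$ new observations, and as many simulations from each candidate, estimate all the numbers $g(E_{ij})$ and $g_l(E_{ij})$. With probability at least $1-\delta$, all the errors are at most $\eta$. Choose $l$ to minimize the maximum over $i,j$ of the estimated difference $|g_l(E_{ij})-g(E_{ij})|$.

For $l=1$, this maximum is at most $7\eta/2$. The chosen candidate thus satisfies $|g_l(E_{l1})-g_1(E_{l1})|\le9\eta$, that is, $\|g_l-g_1\|_1\le18\eta$. Hence $\|g_l-g\|_1\le21\eta$. Replacing $\eta$ by $\eta/21$ and $\delta$ by $\delta/3$ completes the proof. \qed

\begin{thebibliography}{99}\small

\bibitem{AS} Agrawal, R. and R. Srikant (1994). Fast algorithms for mining association rules. \textit{Proc. VLDB}.

\bibitem{ABSV} Awasthi, P., A. Blum, O. Sheffet and A. Vijayaraghavan (2014). Learning mixtures of ranking models. \textit{Proc. NIPS}.

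\bibitem{BD} Blumensath, T. and M. Davies (2009). Iterative hard thresholding for compressed sensing. \textit{Appl. Comput. Harmon. Anal.} 27.

\bibitem{Can} Canonne, C. (2020). A short note on learning discrete distributions. arXiv:2002.11457.

\bibitem{CDKL} Chierichetti, F., A. Dasgupta, R. Kumar and S. Lattanzi (2015). On learning mixture models for permutations. \textit{Proc. ITCS}.

\bibitem{DOS1} De, A., R. O'Donnell and R. Servedio (2020). Sharp bounds for population recovery. \textit{Theory Comput.} 16.

\bibitem{DOS2} De, A., R. O'Donnell and R. Servedio (2021). Learning sparse mixtures of permutations from noisy information. \textit{Proc. COLT}.

\bibitem{DeST} De, A., M. Saks and S. Tang (2016). Noisy population recovery in polynomial time. \textit{Proc. FOCS}.

\bibitem{DST} Dedecker, J., A. Samson and M.-L. Taupin (2011). Estimation in autoregressive model with measurement error. arXiv:1105.1310.

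\bibitem{DS} Donoho, D. and P. Stark (1989). Uncertainty principles and signal recovery. \textit{SIAM J. Appl. Math.} 49.

\bibitem{DKKT} Duchamp, G., A. Klyachko, D. Krob and J.-Y. Thibon (1997). Noncommutative symmetric functions III: deformations of Cauchy and convolution algebras. \textit{Discrete Math. Theor. Comput. Sci.} 1.

\bibitem{DRWY} Dvir, Z., A. Rao, A. Wigderson and A. Yehudayoff (2012). Restriction access. \textit{Proc. ITCS}.

\bibitem{LM} Liu, A. and A. Moitra (2018). Efficiently learning mixtures of Mallows models. \textit{Proc. FOCS}.

\bibitem{LZ} Lovett, S. and J. Zhang (2015). Improved noisy population recovery, and reverse Bonami--Beckner inequality for sparse functions. \textit{Proc. STOC}.

\bibitem{Mal} Mallows, C. (1957). Non-null ranking models. I. \textit{Biometrika} 44.

\bibitem{MW} Mao, C. and Y. Wu (2022). Learning mixtures of permutations: groups of pairwise comparisons and combinatorial method of moments. \textit{Ann. Statist.} 50.

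\bibitem{PSW} Polyanskiy, Y., A. T. Suresh and Y. Wu (2017). Sample complexity of population recovery. \textit{Proc. COLT}.

\bibitem{VV} Valiant, L. and V. Vazirani (1986). NP is as easy as detecting unique solutions. \textit{Theoret. Comput. Sci.} 47.

\bibitem{WY} Wigderson, A. and A. Yehudayoff (2016). Population recovery and partial identification. \textit{Mach. Learn.} 102. Conference version in \textit{Proc. FOCS} 2012.

\bibitem{Yat} Yatracos, Y. (1985). Rates of convergence of minimum distance estimators and Kolmogorov's entropy. \textit{Ann. Statist.} 13.

\bibitem{Zag} Zagier, D. (1992). Realizability of a model in infinite statistics. \textit{Comm. Math. Phys.} 147.

\end{thebibliography}

\end{document}
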